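# Computing constant-factor approximate pure Nash equilibria in undirected multicast games

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a multicast game, every player connects her vertex to a common root, and the cost of each edge is split equally among its users. Pure Nash equilibria always exist, but whether they can be found efficiently, exactly or approximately, is a long-standing question. We give a deterministic polynomial-time algorithm that computes an $O(1)$-approximate pure Nash equilibrium in every undirected multicast game, with arbitrary edge costs. To our knowledge, no constant factor was known even for broadcast games. The algorithm runs local search on a square-root flow cost, one scale of edge costs at a time. Its analysis rests on a structural fact: a suitable local optimum of this cost becomes a global optimum after the arc costs are changed by constant factors.

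## 1 Introduction

Network design with fair cost sharing is a basic model of selfish behavior under economies of scale. Each player buys a path, and the users of an edge pay equal parts of its cost. These are congestion games, so Rosenthal's potential [15] guarantees a pure Nash equilibrium. The guarantee is not constructive, since improvement dynamics can take exponentially many steps [1].

It is therefore natural to ask for a state in which no player can reduce her cost by more than a small factor. The factor should apply to each player's own cost. This requirement is the source of the difficulty: costs may range over exponentially many scales, and a player who is negligible for the potential must still be satisfied. We show that a constant factor can be achieved in polynomial time when the network is undirected and the players share a destination.

**Problem statement and related work.** The model is due to Anshelevich et al. [1]. In a *multicast game* [8], all paths end at one root. A *broadcast game* is a multicast game with a player at every other vertex. Much is known about the quality of equilibria in undirected networks. The price of stability is constant for broadcast games [4] and $O(\log\log n)$ for multicast games with $n$ players [14]. Equilibria reached after a greedy arrival phase are within a polylogarithmic factor of the optimum [7]. These results do not give polynomial-time algorithms.

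Much less is known about computation. Minimizing the potential of a multicast game is NP-hard [1, 8]. Fomin et al. [11] give an algorithm that is exponential in the number of players, and point to polynomial-time computation of an equilibrium as an important open question. With arbitrary terminal pairs, finding an exact equilibrium is PLS-complete in directed networks [17] and in undirected networks [3].

The closest work on approximate equilibria is by Bilò, Flammini, Monaco and Moscardelli [3]. Their algorithm applies to general networks and runs in polynomial time for factors that grow polynomially with $n$. They obtain constant factors in polynomial time on rings. Constant factors are also known for cut games [2] and for congestion games with increasing polynomial latencies [6]. The analysis in [6] requires every equilibrium to have potential within a constant factor of the minimum. This fails under cost sharing, already on two parallel edges.

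**Our contribution.** We prove that there is an absolute constant $\rho$ such that a $\rho$-approximate pure Nash equilibrium of any undirected multicast game can be computed in deterministic polynomial time. We make no assumption on the graph or on the edge costs.

The proof has three parts.

1. We replace the equilibrium condition by a geometric one. A tree is *graded* if its vertices have heights such that the slope of a route with $t$ users is about $1/\sqrt t$, and no much steeper descent is available. Every graded tree is an $O(1)$-approximate equilibrium. Local optima of any concave cost whose slopes are $\Theta(1/\sqrt t)$ are graded, so we may change arc costs by constant factors.
2. We give a polynomial-time local search for the square-root cost. Each of its local optima is the unique global optimum, among tree flows, of such a changed cost. This is the main technical step.
3. We process edge costs from large to small, and change the costs at each scale once that scale has been optimized. By the second part, later phases cannot disturb the flow on much longer edges.

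Several ingredients come from earlier work. Caragiannis, Fanelli, Gravin and Skopalik [6] use phases over polynomially related scales, with a potential argument that limits the effect of a phase on earlier ones; see also [2]. Our heights are a discrete form of the landscape function of branched transport [16]. The recurrence behind the first part resembles the analysis of layered trees by Goel and Post [12]. In the second part we route groups through random representatives, as in [13, 14], and average over cutting levels, as in [5].

**Roadmap.** Section 2 contains the definitions and states the two structural lemmas. Section 3 describes the algorithm, and Section 4 analyzes it. Section 5 lists open problems. The statements of Section 2 are proved in Appendices A and B.

## 2 Definitions and preliminaries

An *instance* consists of a connected undirected graph $G=(V,E)$, a root $r$, positive rational edge costs $c_e$, and $n$ players, each located at a vertex. We also call the costs *lengths*, and write $d(u,w)$ for the shortest-path distance. Edges of cost zero can be contracted beforehand, which affects no player's cost.

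A *state* assigns to each player a path from her location to $r$. She pays $c_e/n_e$ for each of her edges, where $n_e$ is the number of users of $e$. A state is a *$\rho$-approximate equilibrium* if each player pays at most $\rho$ times what she would pay after any unilateral change of path.

We view each edge as two opposite arcs of the same length. A *flow* is a non-negative vector on the arcs whose net outflow at each $v\ne r$ is the number of players at $v$. A *tree flow* $x$ is a flow whose support is a tree $T=T(x)$ directed towards $r$. It is integral and defines a state.

For $v\in T$, let $T[v]$ be the path from $v$ to $r$, and let $T_v$ be the set of descendants of $v$, including $v$. For $v\neq r$, the arc leaving $v$ is $e_v$, its length is $c_v$, and its flow is the *load* $x_v$. Thus $x_v$ is the number of players located in $T_v$. We set $x_r=\infty$. Loads never decrease along $T[v]$.

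All arc cost functions $h_e$ in this paper are concave and non-decreasing, with $h_e(0)=0$. In particular, they are subadditive. We write $h_e'$ for the right derivative. The *landscape* of a tree flow $x$ is the function $\pi(v)=\sum_{e\in T[v]}h'_e(x_e)$ on its tree.

**Claim 2.1.** *Any flow can be turned in polynomial time into a tree flow of no greater cost.*

For an integer $A\ge1$, a tree flow $x$ is *$A$-graded* if there is a function $\pi$ on the vertices of $T(x)$ such that

$$\pi(u)-\pi(v)\ge \frac{c_u}{\sqrt{x_u}}\quad\text{for each arc }e_u=(u,v),\qquad \pi(u)-\pi(w)\le \frac{A\,d(u,w)}{\sqrt{x_u}}\quad\text{for all }u,w\in T(x).$$

**Lemma 2.2.** *An $A$-graded tree flow is a $2(64A^2)^3$-approximate equilibrium.*

We use two kinds of arc costs. The *plain* cost of $e$ is $2c_e\sqrt t$, and $\Phi$ denotes total plain cost. Let $\theta\in(0,1]$ be the constant provided by Lemma 2.4 below. The cost of $e$ *pinned at* a tree flow $x$ is

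$$h^x_e(t)=\begin{cases}c_e\min\{12\sqrt t,\ \theta\sqrt{x_e}+t/\sqrt{x_e}\}&\text{if }x_e>0,\\ 12c_e\sqrt t&\text{if }x_e=0.\end{cases}$$

We write $H^x$ for total pinned cost. Pinning makes unused arcs more expensive. On a used arc, it leaves the slope at the current load unchanged.

**Claim 2.3.** *For $t>0$, the slope of a plain or pinned cost at $t$ lies between $\theta c_e/(12\sqrt t)$ and $12c_e/\sqrt t$. If $x_e>0$, then the plain cost and $h_e^x$ have the same slope at $x_e$.*

The next lemma is the core of the paper. In it, $c_{\min}$ is the smallest length in the instance.

**Lemma 2.4.** *There are a constant $\theta\in(0,1]$ and a polynomial-time procedure* Improve *with the following behavior. Given an instance and a tree flow $x$, it either returns a tree flow whose plain cost is smaller by $\Omega(c_{\min}/n)$, or declares $x$ stable. If $x$ is declared stable, then:*

*(a) Every tree flow $y$ satisfies* $\displaystyle H^x(y)\ge H^x(x)+\sum_{e:\ y_e>0=x_e}c_e$.

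*(b) If an edge $e$ of $T(x)$ lies on a cycle whose edges outside $T(x)$ have length at most $\lambda$, then $c_e\le 24n^{3/2}|V|\lambda$.*

## 3 The algorithm

Let $\nu=n+|V|+|E|$, and let $P$ be a sufficiently large fixed power of $\nu$. Let $c_{\max}$ be the largest length, and set $\tau_j=c_{\max}P^{-10j}$. Let $J$ be the least index with $\tau_J<c_{\min}$. The algorithm maintains a tree flow $y$ through phases $0,\dots,J$. We write $x^j$ for the flow at the end of phase $j$.

Phase $j$ uses the lengths $c^j_e=\max\{c_e,\tau_{j+2}\}$ and the following arc costs, whose total we denote by $H_j$.

- An arc with $c_e\le\tau_j$ has the plain cost $2c^j_e\sqrt t$.
- An arc with $\tau_i<c_e\le\tau_{i-1}$, where $1\le i\le j$, has its cost pinned at $x^{i-1}$.

Thus each arc is pinned once, and its cost function never changes afterwards.

Let $G_j(y)$ be the graph on $V$ consisting of all edges with $c_e\le\tau_j/P^3$ and all edges of $T(y)$ with $c_e\le\tau_j$. Put $G_j=G_j(x^j)$ and $G_{-1}=G$. A *region* of one of these graphs is a connected component that meets the current tree. A region is *coherent* if it contains the tree path between any two of its tree vertices.

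A coherent region is itself an instance. Its root is its tree vertex closest to $r$ along the tree. Its players are those located in it, together with those who enter it on a tree arc; the latter are placed at the head of that arc. Replacing $y$ inside the region by any tree flow of this instance gives a tree flow of $G$.

A *shift* in a coherent region $I$ is specified by two of its tree vertices $u,w$ and an integer $1\le m\le\min\{y_u,n\}$. Within the instance $I$, it removes $m$ units from $T[u]$. It then adds $m$ units to a shortest $u$–$w$ path and to $T[w]$.

> **Algorithm 1.**
>
> 1. Let $y$ be any tree flow.
> 2. For $j=0,\dots,J$:
>    1. For each region $I$ of $G_{j-1}$, repeat the following until neither rule applies.
>       - **Rule 1.** If a shift in $I$ decreases $H_j$ by at least $\tau_{j+2}$, apply it, and restore a tree flow in $I$ by Claim 2.1.
>       - **Rule 2.** Otherwise, run Improve, with lengths $c^j$, on each region of $G_j(y)$ inside $I$. If it returns a better flow for one of them, adopt that flow.
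>    2. Set $x^j=y$.
> 3. Return $x^J$.

Phase $j$ changes only arcs of $G_{j-1}$. Hence $G_j(y)\subseteq G_{j-1}$ throughout the phase, and different regions of $G_{j-1}$ do not interact. All arcs of $G_j(y)$ have plain costs in phase $j$, so Rule 2 decreases $H_j$. We show below that the regions passed to Improve are coherent.

Square roots are evaluated to polynomially many bits. This suffices because every test has slack. We require a step to be taken whenever its stated gain is available, and we allow it when half of that gain is available.

## 4 Analysis of the algorithm

We now prove the main result.

**Theorem 4.1.** *There is an absolute constant $\rho$ such that Algorithm 1 computes a $\rho$-approximate equilibrium of every undirected multicast game, in time polynomial in the size of the input.*

The proof consists of five lemmas. Lemma 4.2 records what Rule 1 achieves, and Lemma 4.3 shows that Rule 2 is well defined. Lemma 4.4 bounds the running time. Lemma 4.5 shows that a phase leaves much longer edges untouched. Lemma 4.6 combines the guarantees of the individual phases.

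We argue by induction on the phases. At the start of phase $j\ge1$, every region of $G_{j-1}$ is coherent, and $x^{j-1}$ has been declared stable in it under the lengths $c^{j-1}$. We write $\pi_j$ for the landscape of the current flow under $H_j$, and $d_I$ for distance within $I$ under $c^j$.

**Lemma 4.2.** *Suppose that Rule 1 does not apply to $y$ in $I$ during phase $j$. Then any two tree vertices $u,w$ of $I$ satisfy*

$$\pi_j(u)-\pi_j(w)\le 13\,d_I(u,w)/\sqrt{y_u}.\tag{1}$$

*Moreover, each arc $e$ on the tree path between $u$ and $w$, with current cost function $h_e$, satisfies*

$$2h_e(y_e)-h_e(y_e+1)-h_e(y_e-1)\le 26\,d_I(u,w).\tag{2}$$

*Proof.* Assume $u\neq w$, so that $d_I(u,w)\ge\tau_{j+2}$. By subadditivity, the shortest path in a shift of $m$ units adds at most $12\sqrt m\,d_I(u,w)$ to the cost. By concavity, the changes on the tree add at most $m(\pi_j(w)-\pi_j(u))$.

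If $u$ is the root of $I$, then (1) is trivial. Otherwise take $m=y_u$. This shift gains less than $\tau_{j+2}$, which gives (1).

For (2), add the corresponding inequalities for the two shifts of one unit, from $u$ to $w$ and from $w$ to $u$. Keep the changes on the tree exact. The left sides of (2), summed over the tree path, are then at most $24d_I(u,w)+2\tau_{j+2}$. Each of them is non-negative. ∎

**Lemma 4.3.** *Whenever Rule 2 is reached, the regions of $G_j(y)$ inside $I$ are coherent.*

*Proof.* For $j=0$, all tree edges belong to $G_0(y)$. So let $j\ge1$. Consider tree vertices $u,w$ joined by a path $Z$ of edges of length at most $\tau_j/P^3$. It suffices to show that every edge on the tree path between them has length at most $\tau_j$.

We have $d_I(u,w)\le\nu\tau_j/P^3$. If an arc on the tree path has cost $2c_e^j\sqrt t$ or $12c_e\sqrt t$, then the left side of (2) is at least $c_e/(2(n+1)^{3/2})$. Hence $c_e\le\tau_j/P^2$.

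Any other arc $e$ on the tree path is a pinned arc of $T(x^{j-1})$, and $c_e>\tau_j$. Such an arc is not in $Z$, so it lies on a cycle contained in the union of $Z$ and the tree path. The edges of this cycle outside $T(x^{j-1})$ have length at most $\tau_j/P^2$, also under $c^{j-1}$. Lemma 2.4(b) gives $c_e\le\tau_j/P$, a contradiction. ∎

**Lemma 4.4.** *The algorithm runs in polynomial time.*

*Proof.* There are $O(1+\log(c_{\max}/c_{\min}))$ phases. In phase $j$, any tree flow in a region of $G_{j-1}$ costs at most $P\tau_{j-1}$. Each step gains at least $\tau_{j+2}/P$. Thus each region needs at most $P^{32}$ steps, and each step takes polynomial time. ∎

The next lemma is where pinning is used.

**Lemma 4.5.** *For $j\ge1$, the flows $x^{j-1}$ and $x^j$ agree on all arcs longer than $P^3\tau_j$.*

*Proof.* Fix a region $I$ of $G_{j-1}$, and let $x$ and $y$ be the two flows in $I$. Form $H^x$ with the lengths $c^{j-1}$. It coincides with $H_j$ on the arcs of $I$ that are longer than $\tau_j$. The remaining arcs contribute at most $P\tau_j$ to either cost, for any tree flow. Since $H_j(y)\le H_j(x)$, we obtain

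$$H^x(y)\le H^x(x)+2P\tau_j.$$

By Lemma 2.4(a), each arc used by $y$ but not by $x$ has length at most $2P\tau_j$.

Now let $e$ be an arc of $T(x)$ with $y_e\ne x_e$. If $y$ uses the opposite arc, the same bound applies to $e$. Otherwise, the net flows on the edge $e$ differ. Since $y-x$ is a circulation, $e$ lies on a cycle of edges on which the net flows differ. The edges of this cycle outside $T(x)$ are used by $y$. Lemma 2.4(b) gives $c_e\le2P^2\tau_j$. ∎

**Lemma 4.6.** *The output $z=x^J$ is $\lceil324/\theta\rceil$-graded.*

*Proof.* Let $\pi=\pi_J$ be the final landscape. We show that

$$\pi(u)-\pi(w)\le27\,d(u,w)/\sqrt{z_u}\qquad\text{for all }u,w\in T(z).\tag{3}$$

By Claim 2.3, the function $12\pi/\theta$ then satisfies both conditions in the definition of a graded flow.

Assume $u\ne w$ and $u\neq r$, and put $d=d(u,w)$. Let $j\ge0$ be the least index with $d>\tau_j/P^4$. Then $j\le J$. Put $\sigma=P^3\tau_{j+1}$, and call an arc *long* if it is longer than $\sigma$. Our parameters give

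$$3\nu\sigma\le d,\qquad 2P\sigma\le d/\sqrt n,\qquad\text{and}\quad 2d\le\tau_{j-1}/P^3\ \text{ if }j\ge1.$$

In particular, any path of length at most $2d$ lies in $G_{j-1}$. Passing to the lengths $c^j$ adds at most $\sigma$ to the length of a path. From now on, $\pi_j$ refers to $x^j$, which satisfies (1) in every region of $G_{j-1}$.

By Lemma 4.5, $z$ and $x^j$ agree on long arcs. A long arc that they use also has the same slope in both. Indeed, either it is already pinned in phase $j$, or it is pinned at $x^j$, which preserves its slope.

Follow the path of $z$ from $u$, and let $\hat u$ be the first vertex that is $r$ or the tail of a long arc on this path. Then $\hat u\in T(x^j)$, $d(u,\hat u)\le\nu\sigma$, and $x^j_{\hat u}\ge z_u$.

The path from $u$ to $r$ consists of long arcs and at most $\nu$ runs of other arcs. Each run contributes at most $12\nu\sigma$ to $\pi(u)$. Each run after $\hat u$ joins two vertices of $T(x^j)$, whose values under $\pi_j$ differ by at most $26\nu\sigma$, by (1). Summing along the path gives

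$$|\pi(u)-\pi_j(\hat u)|\le P\sigma.$$

Define $\hat w$ in the same way. The vertices $\hat u$ and $\hat w$ lie in one region of $G_{j-1}$, at distance at most $d+3\nu\sigma\le2d$ under $c^j$. Applying (1) once more,

$$\pi(u)-\pi(w)\le \pi_j(\hat u)-\pi_j(\hat w)+2P\sigma\le 26d/\sqrt{z_u}+d/\sqrt n.$$

This proves (3). ∎

Theorem 4.1 follows from Lemmas 4.4, 4.6 and 2.2.

## 5 Discussion and open problems

The factor $\rho$ and the exponent of the running time are very large constants, and we have not tried to optimize them. Finding the best factor achievable in polynomial time is a natural next question. Our result does not settle the complexity of exact equilibria in multicast games.

The algorithm is centralized. It reroutes groups of players, and its steps need not be improvements for them. We do not know whether a short sequence of individual improvement moves always leads to an $O(1)$-approximate equilibrium. We also prove no bound on the social cost of the output.

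Finally, both structural lemmas use the common root and the symmetry of distances. It would be interesting to know whether a constant factor is achievable for undirected games with arbitrary terminal pairs.

## Appendix A. Proofs omitted from Section 2

**Proof of Claim 2.1.** Given a flow $y$, assign the length $h'_e(y_e)$ to each arc in its support. Route all supplies along a shortest-path tree in the support. The resulting flow $y'$ satisfies $\sum_e h'_e(y_e)(y'_e-y_e)\le0$. By concavity, it costs no more than $y$. The argument works for arbitrary non-negative supplies. ∎

**Proof of Lemma 2.2.** Put $B=64A^2$, and fix a player located at $v$. For $t\ge1$, let $u(t)$ be the first vertex of $T[v]$ with load at least $t$. Let $X(t)$ be the length of $T[v]$ up to $u(t)$, so that $X(1)=0$. Let $D(t)$ be the distance from $v$ to the nearest tree vertex with load at least $t$.

Fix $t$, and put $u=u(t)$, $u'=u(Bt)$ and $L=X(Bt)-X(t)$. Let $w$ attain $D(B^2t)$. Apply the first grading condition between $u$ and $u'$, and the second to the pairs $(u,w)$ and $(w,u')$. This gives

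$$\frac{L}{\sqrt{Bt}}\le\pi(u)-\pi(u')\le\frac{A\,d(u,w)}{\sqrt t}+\frac{d(u,w)+L}{8\sqrt{Bt}}.$$

Hence $L\le\frac B4\,d(u,w)$. Since $d(u,w)\le X(t)+D(B^2t)$, we obtain

$$X(Bt)\le\tfrac B2\big(X(t)+D(B^2t)\big).$$

Take $t=B^k$, divide by $B^{k+1}$, and sum over $k\ge0$. All sums are finite, and rearranging gives

$$\sum_{k\ge1}B^{-k}X(B^k)\le B^2\sum_{k\ge1}B^{-k}D(B^k).$$

The player's cost is at most $B$ times the left side.

Now consider any deviation. An edge with $t$ current users costs her at least

$$\frac{c_e}{t+1}\ge\frac{c_e}{2}\sum_{k\ge1:\,B^k>t}B^{-k}.$$

On any path from $v$ to $r$, the edges with fewer than $B^k$ users have total length at least $D(B^k)$. So the deviation costs at least $\frac12\sum_{k\ge1}B^{-k}D(B^k)$. The ratio is at most $2B^3$. ∎

**Proof of Claim 2.3.** The two square-root functions have slopes $c_e/\sqrt t$ and $6c_e/\sqrt t$. Where the affine term of $h_e^x$ attains the minimum, each of its two summands is at most $12\sqrt t$. This gives $\theta/(12\sqrt t)\le1/\sqrt{x_e}\le12/\sqrt t$. At $t=x_e$ the affine term is strictly the smaller one, and the slope is $c_e/\sqrt{x_e}$. ∎

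## Appendix B. Proof of Lemma 2.4

Fix an instance and a tree flow $x$ with tree $T$. Throughout this appendix,

$$\pi(v)=\sum_{e\in T[v]}c_e/\sqrt{x_e}$$

is the landscape under plain costs. The procedure depends on an integer constant $R$, which is fixed at the end. The letter $C$ denotes absolute constants that do not depend on $R$ or $\theta$.

Section B.1 defines the procedure. Sections B.2 and B.3 derive one consequence from each of its two tests. Section B.4 combines them.

### B.1 The procedure

Define $\gamma_e(t)=c_e\min\{3\sqrt t,\ t/\sqrt{x_e}\}$, omitting the second term when $x_e=0$. Write $\gamma(z)=\sum_e\gamma_e(z_e)$. An *amount* is a number $k2^{-l}$ with integers $1\le k\le n$ and $l\ge0$, where $2^l\le2^{R+8}n$. The procedure tests two conditions.

**(C1)** Let $\mu$ be an amount. Let $u_1,\dots,u_k\in T$, with $k\le2^{R+6}$ and repetitions allowed, satisfy $\mu\,|\{i:u_i\in T_v\}|\le x_v$ for all $v$. If $z$ ships $\mu$ units from each $u_i$ to a vertex $w\in T$, then

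$$\mu\sum_i(\pi(u_i)-\pi(w))\le\gamma(z).$$

**(C2)** Let $p\in T\setminus\{r\}$. Let $U\subseteq T_p$ be an antichain, meaning that no member is a descendant of another. Choose $w_u\in T\setminus T_p$ for each $u\in U$, and put $\Delta_v=\sum_{u\in U\cap T_v}x_u$. Then

$$\sum_{v\in T_p}\frac{c_v\Delta_v^2}{4x_v^{3/2}}\le\sum_{u\in U}\Big(3\sqrt{x_u}\,d(u,w_u)+x_u\big(\pi(w_u)-\pi(u)\big)\Big).$$

**Claim B.1.** *In polynomial time, one can either decrease $\Phi$ by $\Omega(c_{\min}/n)$ or conclude that (C1) and (C2) hold.*

*Proof.* For (C1), it suffices to consider $w=r$, by extending $z$ along $T[w]$. Let $\bar\gamma$ be $\gamma$ with $3$ replaced by $2$. Remove $\mu$ units from each $T[u_i]$ and add $z$. By concavity and subadditivity, this changes $\Phi$ by at most $\bar\gamma(z)-\mu\sum_i\pi(u_i)$.

Suppose that (C1) fails. By Claim 2.1, it fails for some tree-shaped $z$, whose entries are multiples of $\mu$. If all arcs of $z$ were priced by the linear term of $\gamma$, then $z$ would follow $T$, and equality would hold. So some arc is priced by the square-root term. It follows that

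$$\bar\gamma(z)\le\mu\sum_i\pi(u_i)-c_{\min}\sqrt\mu.$$

There are polynomially many choices of $\mu$ and the $u_i$. For each, we minimize $\bar\gamma$ by dynamic programming over subsets of the sources [9, 10]. The cheapest way to collect a subset $S$ at a vertex either merges two parts of $S$ there, or ends with a shortest path under the lengths $\bar\gamma_e(|S|\mu)$.

For (C2), remove $x_u$ units from $T[u]$ for each $u\in U$. Send them along a shortest path to $w_u$ and then along $T[w_u]$. The paths $T[w_u]$ avoid $T_p$. On the arcs $e_v$ with $v\in T_p$, use

$$2\sqrt{x_v-\Delta_v}\le2\sqrt{x_v}-\frac{\Delta_v}{\sqrt{x_v}}-\frac{\Delta_v^2}{4x_v^{3/2}}.$$

On the other tree arcs use concavity, and on the shortest paths use subadditivity. The decrease in $\Phi$ is at least the left side of (C2) minus its right side, with $3$ replaced by $2$. This quantity is at least $c_{\min}$ if (C2) fails. It can be maximized by dynamic programming up the tree $T_p$, with states $(v,\Delta_v)$.

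In both cases, Claim 2.1 restores a tree flow. ∎

Improve declares $x$ stable if it finds no such improvement. From now on, assume (C1) and (C2). Taking $k=1$ and $\mu=x_u$ in (C1) gives

$$\pi(u)-\pi(w)\le3d(u,w)/\sqrt{x_u}\qquad(u,w\in T).\tag{4}$$

For $u=r$ this inequality is trivial.

**Proof of Lemma 2.4(b).** Let $e=e_p$. The cycle contains a path of edges outside $T$ that joins some $u\in T_p$ to some $w\in T\setminus T_p$. Hence $d(u,w)\le|V|\lambda$. By (C2) with $U=\{u\}$, and by (4),

$$\frac{c_px_u^2}{4x_p^{3/2}}\le6x_u\,d(u,w).$$

The bound follows. ∎

We will use the following estimate several times.

**Claim B.2.** *Let $a,b\in T$ and $0<m\le x_b$. Let $a^*$ be the first vertex of $T[a]$ with load at least $m/64$, and put $D=\pi(a)-\pi(a^*)$. Then the tree path from $a$ to $a^*$ has length at most $D\sqrt m/8$, and*

$$D\le2(\pi(a)-\pi(b))+6d(a,b)/\sqrt m.$$

*Proof.* The arcs before $a^*$ have load less than $m/64$, which gives the first statement. By (4),

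$$\pi(b)-\pi(a^*)\le3d(a,b)/\sqrt m+3D/8.$$

Add $\pi(a)-\pi(b)$ to both sides and rearrange. ∎

### B.2 Gathering many sources

Condition (C1) concerns a bounded number of sources. We extend it to any number, with an error that vanishes as $R$ grows.

**Lemma B.3.** *Let $b\in T$, and let $M\le x_b$ with $4M\in\{1,\dots,n\}$. Let $a:[0,M)\to T$ be a step function such that $\{t:a(t)\in T_v\}$ has measure at most $x_v/2$ for every $v$. Let $F$ be a tree in $G$, directed towards $b$, that contains every $a(t)$. Let $z$ ship each $t$ from $a(t)$ to $b$ along $F$. Then $g=\int(\pi(a(t))-\pi(b))\,dt$ satisfies*

$$g\le\sum_{e\in F}c_e\min\Big\{3\sqrt{2z_e},\frac{z_e}{\sqrt{x_e}}\Big\}+\frac CR\Big(2g+7\sum_{e\in F}c_e\sqrt{z_e}\Big),$$

*where the second term of the minimum is omitted if $x_e=0$.*

*Proof.* Reorder $[0,M)$ according to a depth-first traversal of $F$. The points that use an arc $e$ then form an interval $Z_e$ of length $z_e$.

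Choose $o$ uniformly from $\{0,\dots,R-1\}$. Put $\mu_0=M$ and $\mu_i=M2^{-7-o-(i-1)R}$ for $1\le i\le l$, where $l\geq1$ is the first index with $\mu_l\le1/4$. These numbers are amounts. Each number $M2^{-k}$ occurs among $\mu_1,\dots,\mu_l$ with probability at most $1/R$.

For $i\ge1$, let $a_i(t)$ be the first vertex of $T[a(t)]$ with load at least $2\mu_i$. Put $a_0(t)=b$. Note that $a_l(t)=a(t)$.

*The shipments.* In step $i\in\{1,\dots,l\}$, divide $[0,M)$ into consecutive *groups* of length $\mu_{i-1}$. Divide each group $Q$ into at most $2^{R+6}$ *subgroups* of length $\mu_i$.

Choose a uniformly distributed representative $t_{Q'}$ in each subgroup $Q'$ of $Q$. These choices can be coupled so that, for every $v$, the number of representatives with $a(t_{Q'})\in T_v$ never exceeds the ceiling of its expectation. To see this, send one unit from a node for each $Q'$ to the vertices $a(t)$, according to the uniform distribution on $Q'$, and then along $T$. By flow integrality, this fractional flow is a convex combination of integral flows that round every arc up or down.

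The vertices $a_i(t_{Q'})$ satisfy the hypothesis of (C1) with $\mu=\mu_i$. If $x_v<2\mu_i$, none of them lies in $T_v$. Otherwise, those in $T_v$ account for at most $x_v/2+\mu_i\le x_v$ units.

For $i\ge2$, let $q_Q$ be the first common vertex of the paths in $F$ of all points of $Q$. Also choose a uniform point $t_Q\in Q$. For $i=1$, put $q_Q=b$. Ship flow in four parts:

1. Send $\mu_i$ units from each $a_i(t_{Q'})$ backwards along $T$ to $a(t_{Q'})$.
2. Send them on along $F$ to $q_Q$.
3. If $i\ge2$, send all $\mu_{i-1}$ units backwards along $F$ to $a(t_Q)$.
4. If $i\geq2$, send them on along $T$ to $a_{i-1}(t_Q)$.

Apply (C1) to this shipment. The expectation of its left side is $\int_Q(\pi(a_i(t))-\pi(a_{i-1}(t)))\,dt$. Summing over all groups and steps gives $g$. We bound the right sides part by part, using subadditivity.

*Parts 1 and 4.* Let $D(t)$ be the quantity of Claim B.2 for $a(t)$, $b$ and $m=M$. Since $2\mu_i\le M/64$ for $i\geq1$, these parts use only arcs between $a(t)$ and $a^*(t)$. Such an arc $e$ costs at most

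$$6c_e\sum_{i\ge1:\,2\mu_i>x_e}\mu_i^{-1/2}$$

per unit of $t$. Averaged over $o$, this is at most $Cc_e/(R\sqrt{x_e})$. The total is therefore at most $\frac CR\int D(t)\,dt$. By Claim B.2 and $z_e\le M$,

$$\int D(t)\,dt\le2g+6\sum_ec_e\sqrt{z_e}.$$

*Parts 2 and 3.* Fix $e\in F$. In a step $i\ge2$, a group can use $e$, in either direction, only if it meets $Z_e$ without being contained in it. There are at most two such groups. Step 1 has only one group. For fixed $o$, the expected costs on $e$ are as follows.

- Part 2 of a step with $\mu_i>z_e$ costs at most $3c_e\sqrt{\mu_i}\cdot z_e/\mu_i$.
- Part 2 of a step $i\ge2$ with $\mu_{i-1}\le z_e$ costs at most $6c_e\sqrt{\mu_{i-1}}$.
- At most one step remains. In it, part 2 has expected flow at most $z_e$, divided between at most two groups. By concavity, it costs at most $c_e\min\{3\sqrt{2z_e},z_e/\sqrt{x_e}\}$.
- Part 3 of step $i+1$ costs at most $3c_e\sqrt{\mu_i}\min\{2,z_e/\mu_i\}$.

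The first, second and fourth items total at most

$$Cc_e\sqrt{z_e}\sum_{i\ge1}\min\big\{\sqrt{z_e/\mu_i},\sqrt{\mu_i/z_e}\big\}.$$

Averaged over $o$, this is at most $Cc_e\sqrt{z_e}/R$. Adding all the bounds proves the lemma. ∎

### B.3 Few players can leave a subtree cheaply

Fix $p\in T\setminus\{r\}$, with parent $p'$. The *spine* of $p$ is the set of vertices of $T_p$ with load greater than $x_p/2$. It is a path ending at $p$. For $u\in T_p$, let $\bar u$ be the first spine vertex on $T[u]$, and put

$$\delta_p(u)=\pi(\bar u)-\pi(p')>0.$$

A vertex $u\in T_p$ is an *$(m,\sigma)$-outlet* if there is a *target* $w\in T\setminus T_p$ with $x_u,x_w\ge m>0$ and $d(u,w)\le\sigma\sqrt m$. By (4), such a vertex contributes at most $6\sigma x_u$ to the right side of (C2).

Put $k(m)=1+\log_2(x_p/m)$. Given $\beta\in(0,1/4]$ and a constant $C_0$, call $u$ *cheap for $p$* if it is an $(m,\sigma)$-outlet with

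$$\sigma\le\beta^3\,\delta_p(u)\,k(m)^{3/2}/C_0.$$

We say that a player *passes* the vertices on her path in $T$.

**Lemma B.4.** *There is an absolute constant $C_0$ such that, for all $p$ and $\beta$, fewer than $\beta x_p$ players pass a vertex that is cheap for $p$.*

*Proof.* Suppose otherwise. If a spine vertex $v$ is cheap, put $v'=v$. If none is, averaging gives a spine vertex $v$ with a child $v'$ off the spine such that at least a $\beta$ fraction of the players in $T_{v'}$ pass a cheap vertex. Put $\delta=\delta_p(v)$. In the second case, $\delta_p(u)=\delta$ for all $u\in T_{v'}$.

Say that a set $O\subseteq T_{v'}\cup\{v\}$ *covers* $\alpha$ if at least an $\alpha$ fraction of the players in $T_{v'}$ pass a vertex of $O$. When $v'=v$, every set $O$ used below contains $v$. We need three facts.

*Fact 1. If $O$ consists of outlets with parameter $\sigma$ and covers $\alpha$, then its members with $\pi(u)-\pi(v)\le192\sigma/\alpha$ cover $\alpha/4$.*

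This is clear if $v\in O$. Otherwise, let $U$ consist of the members of $O$ with no proper ancestor in $O$. Their total load $\Lambda$ is at least $\alpha x_{v'}$. Define $\Delta$ as in (C2).

Call $u\in U$ *diluted* if some $q\in T[u]\cap T_{v'}$ has $\Delta_q<\alpha x_q/2$. The topmost such vertices $q$ have disjoint subtrees, so the diluted vertices have total load at most $\Lambda/2$. The left side of (C2) equals

$$\frac14\sum_{u\in U}x_u\sum_{q\in T[u]\cap T_p}\frac{c_q}{\sqrt{x_q}}\cdot\frac{\Delta_q}{x_q}.$$

Consequently,

$$\frac\alpha8\sum_{u\text{ not diluted}}x_u(\pi(u)-\pi(v))\le6\sigma\Lambda.$$

The undiluted vertices that violate the claimed bound therefore have total load at most $\Lambda/4$. This proves Fact 1.

For the other two facts, let $u\in T_v$ be an $(m,\sigma)$-outlet with target $w$, and assume $\pi(u)-\pi(v)\le\sigma$. Then $d(w,v)\le2\sigma\sqrt{x_v}$, and $\pi(w)-\pi(v)\le4\sigma$ by (4). Let $w^*$ be the first vertex of $T[w]$ with load at least $x_v/64$. It lies outside $T_p$. Claim B.2 gives

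$$\pi(w)-\pi(w^*)\le20\sigma.\tag{5}$$

*Fact 2. We have $\delta\le C\sigma$.*

By (5) and Claim B.2, $d(v,w^*)\le5\sigma\sqrt{x_v}$. So $v$ is an $(x_v/64,40\sigma)$-outlet. Apply (C2) with $U=\{v\}$. Its left side is at least $x_v\delta/8$, and its right side is at most $240\sigma x_v$.

*Fact 3. If $l\ge1$ is an integer with $2^lm\le x_v/64$, then some vertex on the tree path from $u$ to $v$ is an $(m',88\sigma/l)$-outlet with $m'\le2^lm$.*

For $0\le j<l$, put $m_j=2^jm$. Let $u_j$ and $w_j$ be the first vertices of $T[u]$ and $T[w]$ with load at least $m_j$. They occur no later than $v$ and $w^*$, respectively. For any $t>0$, we have $\sum_{j:\,m_j\ge t}m_j^{-1/2}\le4t^{-1/2}$. Hence

$$\sum_{j<l}\frac{d(u_j,w_j)}{\sqrt{m_j}}\le4\Big(\frac{d(u,w)}{\sqrt m}+\pi(u)-\pi(v)+\pi(w)-\pi(w^*)\Big)\le88\sigma.$$

The smallest term gives Fact 3.

We now derive a contradiction. Place a cheap vertex in class $i\ge0$ if it has a witness $m$ with $2^i\le k(m)<2^{i+1}$. Put $\beta_i=\beta/(2(i+1)^2)$. Since $\sum_i\beta_i<\beta$, some class $i$ covers $\beta_i$. When $v'=v$, take a class containing $v$. Its members are outlets with

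$$m\le2^{1-2^i}x_p\qquad\text{and}\qquad\sigma_i=\beta^3\delta\,2^{3(i+1)/2}/C_0.$$

Suppose that $i\ge5$, and put $l=2^{i-2}$. Then $2^{2l}m\le x_v/64$. Apply Fact 1, and replace each surviving outlet by the ancestor given by Fact 3. Do this twice. We obtain outlets that cover $\beta_i/16$ and have parameter at most $C\sigma_i/(\beta_il)^2$. One more application of Fact 1, followed by Fact 2, gives

$$\delta\le\frac{C\sigma_i}{\beta_i^3\,4^i}.$$

For $i<5$, the same bound follows from Facts 1 and 2 alone. Substituting for $\sigma_i$ and $\beta_i$ gives $C_0\le C(i+1)^62^{-i/2}$. This is false for every $i$ if $C_0$ is large enough. ∎

### B.4 Proof of part (a)

Fix a tree flow $y$. An arc used by $y$ is *linear* if it belongs to $T$ and the affine term attains the minimum in $h_e^x(y_e)$. The other arcs used by $y$ are *paid*. A linear arc satisfies $y_e\le144x_e$.

A linear arc $e_v$ is *good* if at least half of its users in $y$ are located in $T_v$. A good arc satisfies $y_e\le2x_e$. Define

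$$N=\sum_{e\text{ paid}}c_e\sqrt{y_e},\qquad W=\sum_{e\in T\text{ not good}}c_e\sqrt{x_e},\qquad\Gamma=\sum_{e\in T}c_e\sqrt{x_e}-\sum_{e\text{ linear}}\frac{c_ey_e}{\sqrt{x_e}},$$

and put $\Gamma^+=\max\{\Gamma,0\}$. The first sum in $\Gamma$ equals the sum of $\pi$ over the locations of the players. From the definition of the pinned costs,

$$H^x(y)-H^x(x)\ge12N-\Gamma-\theta W.\tag{6}$$

We bound $\Gamma$ and $W$ in terms of each other and $N$.

**Lemma B.5.** $\Gamma\le9N+\frac CR(N+W+\Gamma^+)$.

*Proof.* Delete the good arcs from $T(y)$. Let $F$ be a remaining component with at least one arc, and let $b$ be its root. Then $b$ is $r$ or the tail of a good arc.

Each player who uses an arc of $F$ enters $F$ at her location or at the head of a good arc. Place mass $1/4$ at this entry vertex. The total mass is at most $x_b$.

At least half of the users of each entering good arc are located in the subtree of $T$ below that arc. Different entering arcs have disjoint sets of users. Hence, for every $v$, at most $2x_v$ players enter $F$ at vertices of $T_v$. Lemma B.3 therefore applies, with $z=y/4$ on $F$.

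Let $L=\sum c_ey_e/\sqrt{x_e}$, summed over the linear arcs that are not good. Then $L\le144W$. Telescoping $\pi$ along each player's path shows that the quantities $4g$ of the components sum to $\Gamma+L$. Multiply the inequality of Lemma B.3 by four, and sum over the components. This gives

$$\Gamma+L\le L+6\sqrt2\,N+\frac CR\big(2(\Gamma+L)+14(N+12W)\big).$$

The lemma follows. ∎

**Lemma B.6.** $W\le C(N+\Gamma^+)$.

*Proof.* Let $K\ge290$ be a constant to be fixed shortly.

*Anchors.* We select some linear arcs as *anchors*, and define sets $Y_v$ of players, working from the leaves of $T$ upwards. For $v\ne r$, start with the players located at $v$ and the members of $Y_q$ for all children $q$ of $v$. Suppose that $e_v$ is linear, and that adding its users in $y$ leaves at most $Kx_v$ distinct players. Then add them and make $e_v$ an anchor. In either case, call the resulting set $Y_v$. By induction,

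$$|Y_v|\le Kx_v.$$

Let $W'=\sum c_e\sqrt{x_e}$, summed over the linear arcs that are not anchors.

*Excursions.* An *excursion* is a maximal non-empty subpath of a player's path in $y$ that contains no anchor. Its start $a$ and its end $b$ both lie in $T$. Let $L$ be its length. Put $m=y_b/144$ if $b\ne r$, and $m=n$ otherwise. Then $m\le x_b$, and each arc of the excursion has $y_e\le144m$.

Take $a^*$ and $D$ from Claim B.2, and put $s=D+8L/\sqrt m$. That claim gives

$$d(a^*,b)\le s\sqrt{m/64},\qquad s\le2(\pi(a)-\pi(b))+168\sum_{e\text{ on the excursion}}\frac{c_e}{\sqrt{y_e}}.$$

Let $S$ be the sum of $s$ over all excursions. Telescoping $\pi$ along each player's path yields

$$S\le2(\Gamma+144W')+168(N+12W').\tag{7}$$

*A charging bound.* An excursion *crosses* $p$ if exactly one of $a,b$ lies in $T_p$. Let $\beta\in(0,1/4]$. Let $X$ be a set of vertices $p\neq r$, each of which is crossed by excursions of at least $2K\beta x_p$ distinct players. We claim that

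$$K\beta^4\sum_{p\in X}c_p\sqrt{x_p}\le CS,\tag{8}$$

where $C$ does not depend on $K$ or $\beta$.

Consider an excursion that crosses $p$. There are three cases.

- If $b\in T_p$, then $b$ is an $(m/64,s)$-outlet for $p$, with target $a^*$.
- If $a\in T_p$ and $a^*\in T_p$, then $a^*$ is an $(m/64,s)$-outlet for $p$, with target $b$.
- Otherwise, $e_p$ lies on the tree path from $a$ to $a^*$.

In the first two cases, the player belongs to $Y_u$, where $u$ is the outlet just named. By Lemma B.4, the topmost cheap vertices for $p$ have total load less than $\beta x_p$. The sets $Y_u$ increase towards the root. So at most $K\beta x_p$ players have a crossing excursion whose outlet is cheap.

For each $p\in X$, charge $c_p/\sqrt{x_p}$ to one crossing excursion of each remaining player who has one. The total charge for $p$ is at least $K\beta c_p\sqrt{x_p}$.

Now fix an excursion. Its charges in the third case total at most $D\le s$. For an outlet $u\in\{a^*,b\}$, group the vertices $p$ that charge it through $u$ according to

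$$i=\lfloor1+\log_2(64x_p/m)\rfloor\ge1.$$

Let $p$ be the member of group $i$ closest to the root. All members of the group lie on $T[u]$ and on the spine of $p$. Their charges therefore total at most $\delta_p(u)$. Since $u$ is not cheap for $p$,

$$\delta_p(u)<C_0\beta^{-3}s\,i^{-3/2}.$$

Summing over $i$ and over the two outlets, the excursion is charged at most $C\beta^{-3}s$. This proves (8).

*Two applications.* No anchor leads into $T_p$ from outside, and the only anchor that can lead out of $T_p$ is $e_p$. Hence a player has an excursion crossing $p$ in either of the following situations:

- She is located outside $T_p$ and uses an anchor whose tail is in $T_p$.
- She is located in $T_p$ and does not use $e_p$ as an anchor.

First let $e_p$ be linear but not an anchor. Then $|Y_p|>(K-144)x_p$. All but $x_p$ members of $Y_p$ are in the first situation, so at least $Kx_p/2$ players cross $p$. Apply (8) with $\beta=1/4$, and then (7). We obtain

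$$KW'\le C_1(N+\Gamma^++W'),$$

where $C_1$ is absolute and independent of $K$. Fix $K\ge2C_1$. Then $W'\le N+\Gamma^+$, and so $S\le C(N+\Gamma^+)$.

Finally, let $e_p$ be any arc of $T$ that is not good. If it is not an anchor, all $x_p$ players located in $T_p$ cross $p$. If it is an anchor, most of its users are located outside $T_p$. Then either at least $x_p/2$ players located in $T_p$ avoid it, or at least $x_p/2$ players located outside $T_p$ use it. In every case, at least $x_p/2$ players cross $p$. Applying (8) with $\beta=1/(4K)$ gives $W\le CS$, which proves the lemma. ∎

It remains to choose the constants. Lemmas B.5 and B.6 together give

$$\Gamma^+\le9N+\frac CR(N+\Gamma^+).$$

Fix $R$ large enough that this implies $\Gamma^+\le10N$. Lemma B.6 then gives $W\le C_2N$ for an absolute integer $C_2\ge1$. Put $\theta=1/C_2$. By (6),

$$H^x(y)-H^x(x)\ge12N-10N-N=N.$$

Every arc with $y_e>0=x_e$ is paid and has $y_e\ge1$. So $N$ is at least the total length of these arcs. This proves part (a) and completes the proof of Lemma 2.4. ∎
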